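\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\def\defn#1{{\bfseries\itshape #1}}

\begin{document}
\title{All pure braids of the $N$-body problem by cabling a body in a collision motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{14cm}
\small\textbf{Abstract.} We prove that every pure braid is realised by a periodic solution of the planar Newtonian $N$-body problem, for every $N\geq4$, all positive masses and every negative energy. Modulo rotations, every pure braid is realised at every value of the angular momentum, zero included. This answers a question of Montgomery for $N\geq 4$. The solutions contain a tight binary which stores energy, keeps time, and changes its members near triple collisions. The proof splits the problem into a motion of $N-1$ bodies with prescribed collision times and a chain of three-body passages. The first is found by convexity and induction, the second by McGehee's blow-up and Birkhoff's normal form, and the two are joined by a degree argument.
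\end{minipage}
\end{center}

\section{Introduction}

A periodic motion of $N$ bodies in the plane draws a braid in space-time. Moore \cite{Moore} asked which braids are drawn by solutions of Newton's equations, and looked for them numerically by minimising the action in a homotopy class. For strong forces, minimisation does give a solution in most classes \cite{Mon98}. For gravitation it fails in general, because a path through a collision has finite action and a minimising sequence can use it to leave its class. Whether every braid is realised is the third of the four open questions in Montgomery's book \cite{Mon25}. In \cite{KKS25} it is described as wide open for $N\geq4$. We answer it for these $N$ and for all masses.

Let $q_i(t)\in\C$ be the position of a body of mass $m_i>0$. The equations of motion are
\begin{equation}\label{newton}
\ddot q_i=-\sum_{k\neq i}m_k\frac{q_i-q_k}{|q_i-q_k|^3},\qquad i=1,\dots,N.
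\end{equation}
The fundamental group of the collision-free configurations is the pure braid group $P_N$, so a collision-free periodic solution determines a conjugacy class of $P_N$. The centre of $P_N$ is generated by a full rotation. A solution that is periodic up to a rotation therefore determines a conjugacy class modulo the centre.

Our \textbf{main results} (Theorem \ref{main} and Corollary \ref{zero}) hold for $N\geq4$, arbitrary masses, any energy $h<0$ and any $g\in P_N$. They state that \eqref{newton} has infinitely many collision-free periodic solutions of energy $h$ whose braid is $g$. They also state that, for every $J\in\R$, there are infinitely many solutions of energy $h$ and angular momentum $J$ which are periodic up to a rotation and whose braid is $g$ modulo the centre. No mass is assumed small, and there is no hypothesis of symmetry or non-degeneracy. The second statement is false for three bodies (Remark \ref{three}). Our method needs a fourth body and gives nothing new for $N=3$.

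The closest earlier result is due to Moeckel and Montgomery \cite{MM}. They realise every class modulo rotations for three equal or nearly equal masses and small non-zero angular momentum, and they leave zero angular momentum open. For more bodies, particular families of braids are known. Some come from symmetric minimisers with equal masses, which descend from the figure eight \cite{CM}; see \cite{Yu,KKS23,KKS25}. Others come from the cabling construction of Fontaine and Garc\'{\i}a-Azpeitia \cite{FG}, who replace one body of a central configuration by a tight binary. That binary keeps its two members for ever, so the braids obtained are reducible.

We also use a tight binary, but we let it change its members. It has size one and carries almost all the energy, while the whole system has size $R\gg1$. On the large scale we see $N-1$ bodies, and from time to time one of them hits the binary. The binary supplies or absorbs whatever energy is needed, so the large motion need not conserve energy at a hit. In return, the time between two hits is fixed by the number of revolutions of the binary. We call the limit a \emph{pinned motion}. Prescribing the collision times is what makes this problem tractable, because on a line the action is then convex. We build almost collinear pinned motions by induction, starting with $N-1$ bodies merged into one and releasing them one at a time. At each stage, a slow rotation of a group of consecutive bodies provides the full twist of that group. These twists generate $P_N$.

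On the small scale a hit is a passage of three bodies near triple collision. They arrive along a line, follow the eccentric Euler solution for many periods, and leave along a line, possibly with a different binary. A small oscillation across the line makes them precess. This precession lets us prescribe the sense in which the next binary revolves. The very many revolutions of the binaries can then be made to cancel, up to the exponents required by $g$.

Several ideas are borrowed. The blow-up of triple collision and the parabolic manifolds are McGehee's \cite{Mc73,Mc74}. The use of spiralling at the Euler configuration, and of a parabolic homographic solution to pass from collision to ejection, comes from Moeckel \cite{Moe89,MM}. The elliptic behaviour of very eccentric Euler solutions is studied in \cite{MSS,ZL,HO}; we prove the part that we need. Binaries serve as a source of energy in the work of Mather and McGehee \cite{MaMc} and of Xia \cite{Xia}. Chains of collision arcs go back to Poincar\'e's second species solutions; see \cite{BM}. Our degree argument is a version of the method of windows \cite{EM}.

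In section 2 we fix the notation and define pinned motions. In section 3 we construct pinned motions that carry a given braid. In section 4 we construct the passages near triple collision. In section 5 we cable a pinned motion and prove the main results.

\section{Problem setting}

\subsection{Blocks and twists}

We fix the centre of mass at the origin and label the bodies so that
\[
m_1\geq m_2\geq\dots\geq m_N .
\]
Braids are based at the convex set where $\operatorname{Re}q_1<\dots<\operatorname{Re}q_N$. Relative position vectors always point from lower to higher labels.

A \defn{block} is a set $C=\{i,i+1,\dots,j\}$ of labels. To \defn{merge} $C$ is to replace its bodies by one body, of their total mass, at their centre of mass. We write $P_C$ for the pure braid group of these bodies and $T_C$ for their full twist, which is central in $P_C$. If $|C|=2$, then $T_C$ generates $P_C$.

\begin{lemma}\label{generate}
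If $|C|\geq3$, every element of $P_C$ has the form $T_C^m w_1\cdots w_K$, where the $w_l$ belong alternately to $P_{C\setminus\{i\}}$ and $P_{C\setminus\{j\}}$. The integer $m$ is the linking number of the strands $i$ and $j$.
\end{lemma}

\begin{proof}
All the Artin generators $A_{kl}$ of $P_C$ except $A_{ij}$ lie in one of the two subgroups. The central element $T_C$ is a product in which each generator occurs once \cite{Birman}.
\end{proof}

Since trivial factors are allowed, $K$ can be taken as large as we wish.

\subsection{Essential problems}

Each problem below consists of finitely many equations for equally many unknowns, which describe finitely many pieces of orbits. It is \defn{essential} on a relatively compact open set if the equations are continuous on the closure, have no solution on the boundary, and have odd Brouwer degree. An essential problem has a solution. We use the following standard facts.

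\begin{description}
\item[(D1)] Being essential is preserved by homotopies with no solution on the boundary, hence by uniformly small perturbations. It is also preserved when an equation is multiplied by a positive constant, or when the open set is shrunk to a neighbourhood of the solutions.
\item[(D2)] If $F_1(u)=0$ is essential on $U$, and $F_2(u,\cdot)=0$ is essential on $V$ for every $u\in\overline U$, then the joint problem is essential on $U\times V$.
\item[(D3)] Coordinates may be changed. Equations that determine some unknowns uniquely, with local degree $\pm1$, as continuous functions of the others may be eliminated or introduced. In particular, an orbit may be cut into pieces joined by matching equations.
\end{description}

Periodic problems are posed modulo rotations, with the same total angular momentum $J$ on all pieces. This $J$ is one more unknown, and we add one of two equations.

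\begin{description}
\item[(R1)] The argument of $q_N-q_1$ increases by $2\pi m$ in one period, where $m$ is the linking number of the strands $1$ and $N$ in the given braid $g$.
\item[(R2)] The value of $J$ is prescribed. For the pinned motions below this value is zero.
\end{description}
Under \textbf{(R1)} a solution is periodic in the inertial frame. Under \textbf{(R2)} all statements about braids are understood modulo the centre of $P_N$.

Binary collisions are regularised as by Levi-Civita. An orbit that passes near one has a pericentre, and the following data at the pericentre are analytic coordinates on the set of such orbits:
\begin{equation}\label{peri}
(t,\ G,\ E,\ \varphi,\ \xi).
\end{equation}
Here $t$ is the time, $G$ and $E$ are the angular momentum and the Kepler energy of the pair, $\varphi$ is the direction opposite to the pericentre, and $\xi$ is the state of the system with the pair merged. The orbit collides if and only if $G=0$, and then $\varphi$ is the direction of the collision.

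\subsection{Pinned motions}

\begin{definition}
A \defn{schedule} is a periodic division of the time axis into \defn{phases}, separated by \defn{events}. Each event carries a block with fewer than $N$ elements. Each phase carries a block, its \defn{core}, which is obtained from the block of either adjacent event by removing at most one end point.

A \defn{pinned motion} for the schedule obeys, during each phase, Newton's equations with the core merged. At an event with block $C$, each adjacent core different from $C$ collides with the remaining body of $C$, and the system with $C$ merged has continuous positions and velocities. There are no other collisions.
\end{definition}

Nothing is required of $E$ and $\varphi$ at these collisions. In the coordinates \eqref{peri}, a collision at the time $t_*$ is expressed by the equations $G=0$ and $t=t_*$. We need two kinds of schedules.

\begin{description}
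\item[($\mathbf{A}_k$)] The cores have alternately $k$ and $k-1$ elements. The first phases are called \defn{rests} and the second \defn{arcs}. The block of an event is the core of the adjacent rest.
\item[($\mathbf{B}_k$)] All cores have $k$ elements. All events have blocks with $k+1$ elements and are called \defn{hits}.
\end{description}

The \defn{tidal coefficient} of a core at the position $q_c$ is the complex number
\[
Q=\sum_l m_l\,\frac{(q_l-q_c)^2}{|q_l-q_c|^5},
\]
where the sum is over the other bodies. Let $0<\eta<1/10$. A pinned motion is \defn{$\eta$-straight} if an angle $\theta$ can be attached to each phase in such a way that:
\begin{itemize}
\item the directions of the collisions at the ends of the phase differ from $\theta$ by less than $\eta$;
\item throughout the phase, $Q\neq0$ and $|\arg Q-2\theta|<2\eta$;
\item the angles of consecutive phases differ by less than $\eta$.
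\end{itemize}
This is an open condition on pinned motions.

An $\eta$-straight motion determines a braid. During each phase, replace the core by a short segment of direction $\theta$ that carries its bodies in order. Just before and just after an event, the bodies of its block are close together, far from the others, and ordered by their projections on the direction $\theta$. Such configurations form a convex set, so the two sides can be joined canonically. A \defn{dressing} inserts into the resulting loop, at some phases and events, elements of the pure braid group of the corresponding core or block.

\begin{definition}
Fix $g$ and $\eta$. A schedule is \defn{good} if the problem of finding a pinned motion is essential on an open set in which every solution is $\eta$-straight and, after one fixed dressing, has the braid $g$. For $\mathbf{A}_k$ only the rests are dressed, and for $\mathbf{B}_k$ only the hits.
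\end{definition}

\section{Construction of pinned motions}

\subsection{Collision arcs of three bodies}

Consider any three positive masses in a fixed order on a line. With the mass metric, their configurations $x$ form a sector in a Euclidean plane. Its walls are spanned by unit vectors $\mathbf e_1,\mathbf e_2$, and its angle $\vartheta$ is acute. The force function is $U=\sum_{i=1}^3k_i/\langle \mathbf n_i,x\rangle$, with $k_i>0$, unit vectors $\mathbf n_i$, and $\mathbf n_i\perp\mathbf e_i$ for $i=1,2$. On the wall $\mathbf e_i$ two bodies are merged, and $r=|x|$ obeys $\ddot r=-c_i/r^2$ with $c_i>0$. Planar configurations are written $x+iy$, and variations of $y$ are called \defn{normal}.

We study solutions that go in unit time from a collision on the first wall to a collision on the second. Let $r,r'$ be the sizes at the two ends, and $p,p'$ the radial velocities of the merged systems. An end is called parabolic or elliptic when the merged system is so.

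\begin{lemma}\label{convex}
For all $r,r'>0$ there is a unique path in the closed sector that minimises the action from $r\mathbf e_1$ to $r'\mathbf e_2$. It has no interior collision and depends analytically on $(r,r')$. Its action $\mathcal A(r,r')$ has a positive definite Hessian, and $p=-\partial_r\mathcal A$, $p'=\partial_{r'}\mathcal A$.
\end{lemma}

\begin{proof}
The action is strictly convex and coercive on $H^1$ paths with given ends. At an interior collision, some mutual distance would satisfy $d^2=O(|t-t_0|)$, so that $\int d^{-2}\,dt=\infty$. Pushing the path into the sector near $t_0$ would then decrease the action at an infinite rate. A collinear Jacobi field which preserves both collisions, their times and the end points belongs to $H^1_0$, so it vanishes by convexity. The implicit function theorem in regularised variables gives analyticity. Finally, $\mathcal A-\frac12|r\mathbf e_1-r'\mathbf e_2|^2$ is a partial minimum of a convex functional, hence convex.
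\end{proof}

Call this arc \defn{regular} if the rotation $y=x$ spans the normal Jacobi fields that preserve both collisions and have zero angular momentum. This means that a certain analytic function of $(r,r')$ does not vanish. A regular arc belongs to a smooth family of planar collision arcs, parametrised modulo rotations by $(r,r',J)$. By reflection symmetry their radial velocities are even in $J$, and the angle between their end configurations is $\kappa J+O(J^3)$. Put
\[
\hat\kappa=\kappa-\frac{p}{c_1}+\frac{p'}{c_2},
\]
which is a meromorphic function of $(r,r')$.

\begin{lemma}\label{regular}
There is an arc with both ends parabolic and $p<0<p'$. Arbitrarily close to it there are regular arcs with a chosen end parabolic and the other elliptic. There are also arbitrarily close regular arcs with both ends elliptic and $\hat\kappa\neq0$.
\end{lemma}

\begin{proof}
The function $\mathcal A-2\sqrt{2c_1r}-2\sqrt{2c_2r'}$ is strictly convex and coercive. Its minimum is interior, because the square roots have infinite slope at zero. This is the required arc. The gradient of the function is a local diffeomorphism there, so the energies of the two ends are local coordinates. Minimising in $r$ alone shows that the arcs with an incoming parabolic first end form an analytic graph over $r'\in(0,\infty)$. On it $r/r'\to\cos\vartheta$ as $r'\to\infty$. The other end is similar. By analyticity it is now enough to show that arcs are regular when $r'\to\infty$ with $r/r'$ in a compact subset of $(0,\infty)$, and that $\hat\kappa\neq0$ for large $r=r'$.

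Divide all lengths by $r'$. This multiplies $U$ by $\varepsilon=r'^{-3}$, and the arc converges to a straight segment, in $H^1$ and in $C^1$ away from its ends. Near $t=0$ the distance $d=\langle\mathbf n_1,x\rangle$ satisfies $\ddot d=-\varepsilon k_1/d^2+O(\varepsilon)$. Hence $\dot d^2=2\varepsilon k_1/d+v^2+o(1)$ with $v>0$, and so
\begin{equation}\label{hardy}
\frac{\varepsilon k_1}{d^3}\leq\min\Big\{\frac{2}{9t^2},\ O\Big(\frac{\varepsilon}{t^3}\Big)\Big\}.
\end{equation}
The same holds at $t=1$. The normal second variation is
\[
\int_0^1\Big(|\dot y|^2-\varepsilon\sum_i k_i\frac{\langle\mathbf n_i,y\rangle^2}{\langle\mathbf n_i,x\rangle^3}\Big)dt .
\]
Since $2/9<1/4$, Hardy's inequality shows that it is uniformly coercive on $H^1_0$.

A normal Jacobi field that preserves both collisions lies in $H^1$. After subtracting a rotation, it has $y(0)=0$ and $y(1)=\theta\mathbf e_2$. By coercivity it is determined by $\theta$. It converges to $\theta t\mathbf e_2$, because the potential term evaluated on $t\mathbf e_2$ tends to zero by \eqref{hardy} and dominated convergence. Its angular momentum $\langle x,\dot y\rangle-\langle\dot x,y\rangle$ is therefore $\theta((r/r')\cos\vartheta+o(1))$. Thus the arc is regular, and $\kappa=O(r'^{-2})$ in the original units. For $r=r'$, both $-p$ and $p'$ are asymptotic to $r'(1-\cos\vartheta)$, so $\hat\kappa>0$.
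\end{proof}

\subsection{Episodes}

An \defn{episode} is a pinned motion of three bodies made of $K$ arcs, which run alternately from one wall to the other and are separated by rests. A \defn{closed} episode is periodic up to a rotation. An \defn{open} episode begins with an incoming parabolic end and finishes with an outgoing one. The \defn{angle} $\Theta$ of an episode is the total rotation of the line of the bodies. In the open case it is measured between the directions $\varphi$ of the two parabolas.

\begin{lemma}\label{episode}
Fix $\Theta_0>0$ and the first wall. For all large $K$, even in the closed case, the durations can be chosen so that each rest is longer than the preceding arc and the following holds. The problem of finding an episode with a given angle $\Theta\in[-\Theta_0,\Theta_0]$ is essential, on a set independent of $\Theta$. In the closed case the same is true with $J=0$ in place of the equation for $\Theta$. During each phase of a solution, all relative vectors make an angle $O(1/K)$ with one direction.
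\end{lemma}

\begin{proof}
Take from Lemma \ref{regular} an arc with elliptic ends and $\hat\kappa\neq0$. The rectilinear Kepler motion that follows an outgoing elliptic end returns to any incoming end with the same wall and the same energy. So this arc and its time reverse can be repeated alternately. In the open case we begin and finish with regular arcs having one parabolic end, rescaled so that the energies match. All the elliptic ends are almost parabolic, so the rests are longer than the arcs. We obtain a collinear episode and keep its durations.

For small $J$, the arcs and rests are determined by the sizes $r_1,\dots,r_{2K}$ at the events. The remaining equations say that the radial velocities match and, in the open case, that the extreme ends are parabolic. For $J=0$ they say that $(r_l)$ is a critical point of the sum of the actions, to which two convex terms $-2\sqrt{2c_ir}$ are added in the open case. The action of a rest is convex, as in Lemma \ref{convex}. Every $r_l$ is an end of an arc, so the Hessian has a positive lower bound independent of $K$.

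Each equation involves at most three of the $r_l$, and changes with $J$ by $O(J^2)$ in $C^1$. Fix $L>0$. For $|J|\leq L/K$ and large $K$ there is thus a unique nearby solution. It is non-degenerate and lies at a Euclidean distance $O(\sqrt KJ^2)$ from the collinear one.

A collinear rest on the wall $\mathbf e_i$, which starts and ends with the radial speed $|p|$, has $\int r^{-2}dt=2|p|/c_i$. Adding the angles of the arcs and rests gives
\[
\Theta=J\,(K\hat\kappa+O(1))+o(1).
\]
If $L$ is large, the values at $J=\pm L/K$ lie on opposite sides of $[-\Theta_0,\Theta_0]$. This proves essentiality. The last claim follows from $J=O(1/K)$ and smooth dependence in regularised variables.
\end{proof}

\subsection{Reduction of the core}

\begin{lemma}\label{fill}
Let a schedule of type $\mathbf A_k$ be good, with $k\geq3$. Subdivide each rest finely enough. Give each new phase a core obtained by removing either end point from the core of the rest. Then the resulting schedule of type $\mathbf B_{k-1}$ is good, with the dressing of each rest moved to one of its hits.
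\end{lemma}

\begin{proof}
Consider a new phase of length $d$ in a rest with core $C$. Let $u$ join the two parts of $C$, and let $m_C$ be their total mass. Measure $u$ in units of $d^{2/3}$ and time in units of $d$. Then
\[
\ddot u=-m_C\frac{u}{|u|^3}+d^2\Big(\mu u+\frac32Q\bar u+O(d^{2/3}|u|)\Big),
\]
where $\mu$ is real and $Q$ is the tidal coefficient at the start of the phase. After regularisation the system is smooth in $d^{1/3}$.

Eject the pair in a direction $\psi$ with a negative energy. The time of the next pericentre is the Kepler period up to $O(d^2)$. The angular momentum there is
\[
d^2\Big(\frac32\operatorname{Im}(Qe^{-2i\psi})\int|u|^2dt+O(d^{1/3})\Big).
\]
By the implicit function theorem, a unique energy and a unique $\psi$ near $\frac12\arg Q$ make the pair collide again at the end of the phase. We take the branch of $\frac12\arg Q$ near the angle $\theta$ of the rest.

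We eliminate these unknowns by \textbf{(D3)}. The system with $C$ merged then feels an additional force $O(d^{4/3})$. So its evolution through the rest converges uniformly to the original one as the mesh tends to zero, and \textbf{(D1)} applies.

Attach the angle $\theta$ of the rest to all its new phases. The tidal coefficient of a new core is dominated by the other part of $C$, which stays in the direction $\psi+o(1)$. Hence the solutions are $\eta$-straight, and their undressed braid is unchanged.
\end{proof}

\begin{lemma}\label{resolve}
If $k\geq3$ and there is a good schedule of type $\mathbf B_k$, then there is a good schedule of type $\mathbf A_k$ in which each rest is longer than the preceding arc.
\end{lemma}

\begin{proof}
Consider a hit at the time $t_*$, with block $C$ and dressing $T_C^mw_1\cdots w_{K-1}$ as in Lemma \ref{generate}. Regard $C$ as three bodies: its first body, its merged interior, and its last body. We replace the hit by an open episode of these three, with lengths multiplied by $\varepsilon$ and times by $\varepsilon^{3/2}$. The cores before and after the hit determine the first wall and the parity of $K$. The old phases become rests. For small $\varepsilon$ the new schedule has type $\mathbf A_k$ and the required lengths.

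The old phase before the hit and the start of the episode belong to the same merged system. We match them by continuing both to their pericentres and comparing the coordinates \eqref{peri}. If tildes denote the data of the episode in its own units, the equations are
\[
t=t_*+\varepsilon^{3/2}\tilde t,\qquad G=\varepsilon^{1/2}\tilde G,\qquad \xi=\tilde\xi,\qquad \tilde E=\varepsilon E,\qquad\tilde\varphi=\varphi .
\]
We do the same after the hit. As $\varepsilon\to0$, the effect of the other bodies on the episode tends to zero, and so does the change of $\tilde\xi$ during it. The first three equations therefore converge to those of the old hit. The last two converge to the conditions that the episode be open and have the directions $\varphi^\pm$ of the old collisions. We lift them by requiring
\[
\Theta=2\pi m+\varphi^+-\varphi^-,\qquad|\varphi^+-\varphi^-|<3\eta .
\]
For large $K$ the limit problem is essential by Lemma \ref{episode} and \textbf{(D2)}. So is the problem for small $\varepsilon$.

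In the episode, and in the old phases close to it, the tidal coefficient of the core is dominated by the other bodies of $C$. Their directions are controlled up to $O(1/K)+o(1)$. Thus the solutions are $\eta$-straight if $K$ is large and then $\varepsilon$ is small. The undressed episode contributes $T_C^m$. The cores of its rests are alternately the two blocks of Lemma \ref{generate}, and we dress them with the $w_l$.
\end{proof}

\begin{proposition}\label{pinned}
Let $N\geq4$. For every $g\in P_N$ and every $\eta$, under either \textbf{\upshape(R1)} or \textbf{\upshape(R2)}, there is a good schedule of type $\mathbf A_3$ in which each rest is longer than the preceding arc.
\end{proposition}

\begin{proof}
Write $g$ as in Lemma \ref{generate} with $C=\{1,\dots,N\}$. Take a closed episode of the masses $m_1$, $m_2+\dots+m_{N-1}$ and $m_N$, with $\Theta=2\pi m$ or with $J=0$, and dress its rests with the $w_l$. For large $K$ this is a good schedule of type $\mathbf A_{N-1}$. Lemmas \ref{fill} and \ref{resolve} lead from $\mathbf A_k$ to $\mathbf B_{k-1}$, and on to $\mathbf A_{k-1}$, as long as $k\geq4$.
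\end{proof}

\section{Passages near triple collision}

In this section we consider the three bodies of a block, renamed $1,2,3$, so that $m_1\geq m_2\geq m_3$.

\subsection{The Euler configuration}

Let $\mathbf a$ be the collinear central configuration with this order, of unit length in the mass metric. Let $\mathbf b$ be a real unit configuration orthogonal to it. At $\mathbf a$, the operator $y\mapsto\big(\sum_km_k(y_i-y_k)/r_{ik}^3\big)_i$ has the eigenvectors $\mathbf a$ and $\mathbf b$. Write their eigenvalues as $\Omega$ and $(1+\beta)\Omega$.

\begin{lemma}\label{beta}
We have $\beta\geq7/16$.
\end{lemma}

\begin{proof}
Put $a=r_{12}$, $b=r_{23}$ and $c=a+b$. The equations of a central configuration are
\[
\Omega=\frac{m_1+m_2}{a^3}-\frac{m_3}{a}\Big(\frac1{b^2}-\frac1{c^2}\Big)=\frac{m_2+m_3}{b^3}-\frac{m_1}{b}\Big(\frac1{a^2}-\frac1{c^2}\Big).
\]
Let $\phi(a)=(a^2+ac+c^2)/(a^3c^2)$, which is decreasing for fixed $c$. The equations give $m_1\phi(a)+m_2/a^3=m_3\phi(b)+m_2/b^3$, so $t=a/c\geq1/2$. Subtracting both expressions for $\Omega$ from the trace of the operator gives $\beta\Omega\geq m_1(t+t^2+t^3)/a^3$. Since $\Omega\leq2m_1/a^3$, the claim follows.
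\end{proof}

Write configurations near $\mathbf a$ as
\[
q=re^{i\theta}\,\frac{\mathbf a+(x+iy)\mathbf b}{\sqrt{1+x^2+y^2}} .
\]
The \defn{Euler parabola} is the homographic solution with $x=y=0$, zero energy and $J=1$. With its true anomaly $f\in(-\pi,\pi)$ as time, the linearised equations of the shape are
\begin{equation}\label{lin}
x''-2y'=(3+2\beta)wx,\qquad y''+2x'=-\beta wy,\qquad w=\frac1{1+\cos f}.
\end{equation}

We now use McGehee's blow-up \cite{Mc74,Moe89} near the equilibrium that describes ejection with the shape $\mathbf a$. Take $\tau=\log r$ as time, put $j=J/\sqrt r$, and eliminate the radial velocity by the energy relation. The energy $h$ enters only through $hr$. There are combinations $x_u,x_s$ of $x$ and $dx/d\tau$, and a complex combination $Y$ of $y$ and $dy/d\tau$ with $y=\operatorname{Re}Y$, in which the equations take the following analytic form. With $X=(hr,j,x_u,x_s,Y)$,
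\begin{equation}\label{local}
\begin{gathered}
\frac{d(hr)}{d\tau}=hr,\qquad\frac{dj}{d\tau}=-\frac j2,\qquad\frac{dx_{u}}{d\tau}=\mu_{u}x_{u}+O(|X|^2),\qquad\frac{dx_{s}}{d\tau}=\mu_{s}x_{s}+O(|X|^2),\\
\frac{dY}{d\tau}=\Big(-\frac14+i\omega\Big)Y+O\big(|X||Y|+|j||x_u|+|j||x_s|\big),\qquad\frac{d\theta}{d\tau}=O(|j|+|Y|).
\end{gathered}
\end{equation}
Here $\mu_u>0$ and $\mu_s<-3/2$ are the roots of $2\mu^2+\mu=3+2\beta$. The frequency $\omega=\sqrt{\beta/2-1/16}$ is positive by Lemma \ref{beta}. The remainder in the equation for $Y$ has this form because the collinear motions and the homographic motions are invariant.

The unstable manifold of $X=0$ consists of the collinear ejection orbits. For $h=-1$ we label them by the value $p$ of $x_u$ at a small fixed size $r_0$. The stable manifold consists of the solutions of zero energy that escape with the limiting shape $\mathbf a$. The \defn{amplitude} of such a solution is
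\[
z=\lim r^{1/4-i\omega}\,Y
\]
as $r\to\infty$. The limit exists by \eqref{local} and is analytic on the stable manifold. The same limit as $r\to0$ defines the amplitude of a normal Jacobi field with $J=0$ along an ejection orbit, and it determines the field up to a rotation. By time reversal these definitions also apply to incoming solutions. If a solution with $J=1$ and amplitude $\zeta$ is rescaled to the angular momentum $J>0$, its amplitude becomes $J^{1/2-2i\omega}\zeta$.

\begin{lemma}\label{transition}
Let $h=-1$ and fix a small $j_0>0$. Prescribe small values of $(x_s,Y)$ at the entry $j=j_0$, and of $p=x_u$ at the exit $r=r_0$. For small $J>0$ there is a unique solution with these data that stays near $X=0$, and it depends continuously on them. As $J\to0$, uniformly in the data:
\begin{enumerate}
\item the entry converges to a point of the stable manifold, whose amplitude for $J=1$ we call $\zeta$, and the variation of $\theta$ converges to its variation from that point on;
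\item the exit converges to the ejection orbit $p$;
\item at the exit, $J^{-1/2}Y$ differs by $o(1)$ from the normal Jacobi field of amplitude $J^{-2i\omega}\zeta$ along that orbit.
\end{enumerate}
\end{lemma}

We call this solution, or its time reverse, a \defn{transition}.

\begin{proof}
This is Shilnikov's boundary value problem at a hyperbolic equilibrium \cite{Sh,Deng}, on an interval $[\tau_0,\tau_1]$ of length $\log(r_0j_0^2/J^2)$. It has a unique small solution, which is continuous in the data and satisfies $|X|=O(e^{-c(\tau-\tau_0)}+e^{-c(\tau_1-\tau)})$ for some $c>0$. Its two ends converge to the stable and unstable manifolds as the length tends to infinity.

Put $V=J^{-1/2}r^{1/4-i\omega}Y$. By \eqref{local},
\[
\frac{dV}{d\tau}=O\big(|X||V|+\sqrt j\,|X|\big).
\]
So $V$ is bounded, and it varies by $O(e^{-cT})$ on $[\tau_0+T,\tau_1-T]$. On the first $T$ units of time, $J^{2i\omega}V$ converges to its value along the limiting solution of zero energy. On the last $T$ units, $j$ and $Y$ tend to zero, so $V$ obeys the linearised equation up to $o(1)$. Letting $T\to\infty$ proves the third claim. The claim on $\theta$ follows from $|Y|=O(\sqrt j)$.
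\end{proof}

\subsection{Scattering along the Euler parabola}

The next lemma is the transversality property on which the passages depend.

\begin{lemma}\label{wronskian}
Let $\beta>0$, and let $(x,y)$ be the solution of \eqref{lin} that decays like $r^{\mu_s}$ as $f\to\pi$. Its symplectic product with the reflected solution $(x(-f),-y(-f))$ is not zero.
\end{lemma}

\begin{proof}
Put $\pi_y=y'+2x$. The product equals $2(y\pi_y-xx')$ at $f=0$, and we show that this is positive.

Let $\sigma=-2\mu_s>3$, so that $\sigma(\sigma-1)=6+4\beta$, and let $c=\cos(f/2)$. On $(0,\pi)$ the solution has the Frobenius expansion
\[
x=\sum_ka_kc^k,\qquad y=\sin\frac f2\sum_kb_kc^{k+1},\qquad k=\sigma,\sigma+2,\dots,\quad a_\sigma=1 .
\]
Put $b_{\sigma-2}=0$ and
\[
d_k=kb_{k-2}+4a_k,\qquad t_k=\frac{k(k+1)}{k(k+1)+2\beta},\qquad D_k=(k+4)(k-1)-4\beta>0 .
\]
Substitution in \eqref{lin} gives
\[
b_k=\frac{t_kd_k}{k+1},\qquad D_ka_{k+2}=(k^2-16)a_k+4(1-t_k)d_k .
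\]
We claim that
\begin{equation}\label{cone}
b_k>0\qquad\text{and}\qquad-(k-1)a_{k+2}\leq b_k .
\end{equation}
For $k=\sigma$ we have $d_k=4$ and $D_k=4\sigma+2$. The second inequality then reads $(\sigma^2-1)(16t_\sigma-\sigma^2)\leq t_\sigma(16\sigma+8)$. It follows from $t_\sigma\leq1$ and $(\sigma^2-1)(16-\sigma^2)\leq56$.

For the later indices $k>5$, the induction hypothesis gives $d_k>0$ and $d_k\geq-(k-4)(k+1)a_k$. Hence $b_k>0$ and
\[
-D_ka_{k+2}\leq d_k\Big(\frac{k+4}{k+1}-4(1-t_k)\Big).
\]
So it is enough that $3k(1-t_k)\geq4\beta t_k/(k-1)$. This is $6/(k+1)\geq4/(k-1)$, which is true.

By \eqref{cone}, $y>0$ on $(0,\pi)$. Compare the series for $x'$ and $y$ as $f\to0$. Each single term tends to zero, so \eqref{cone} also gives
\begin{equation}\label{slope}
x'(0)\leq\tfrac12y(0).
\end{equation}
Next, $\pi_y'=-\beta wy$ and $\pi_y(\pi)=0$. Therefore $\pi_y(0)=\beta\sum b_k/k>0$.

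The function $x_0=\sin f\,(1+\cos f)$ solves $x_0''=(3w-4)x_0$, while $x''=((3+2\beta)w-4)x+2\pi_y$. Integrating the derivative of their Wronskian gives $x(0)=\int_0^\pi(\pi_yx_0+\beta x\sin f)\,df$. Substitute $2x=\pi_y-y'$ and integrate by parts to obtain
\[
x(0)=(2+\beta)\pi_y(0)-\frac{\beta(1+\beta)}2\int_0^\pi y\,df=\beta\sum_k\frac{b_k}{k}\Big(1+\frac{2(1+\beta)}{k+2}\Big).
\]
Thus $x(0)>\pi_y(0)$. It follows that $y'(0)<0$, and hence $y(0)>0$.

If $\sigma\geq4$, all the $a_k$ are non-negative, so $x'(0)\leq0$ and we are done. If $\sigma<4$, then $\beta<3/2$, and the last sum gives $x(0)<2\pi_y(0)$. We conclude by \eqref{slope}.
\end{proof}

\begin{lemma}\label{scatter}
For zero energy and $J=1$, the solutions with the limiting shape $\mathbf a$ in the past and those with this limiting shape in the future meet transversally along the Euler parabola. Near it, their intersection is parametrised by the incoming amplitude $\zeta$. The outgoing amplitude
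\[
\mathcal M(\zeta)=M\zeta+O(|\zeta|^2)
\]
is analytic and reverses area, and $M$ is a real linear involution. The total variation of $\theta$ is
\begin{equation}\label{excess}
2\pi-c\,(|\zeta|^2+|M\zeta|^2)+O(|\zeta|^3),\qquad c\neq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be the solution of Lemma \ref{wronskian} and $\hat u$ its reflection. In the space of solutions of \eqref{lin}, the two manifolds are tangent to the symplectic complements $u^\perp$ and $\hat u^\perp$. On $u^\perp$ the outgoing amplitude has the kernel $\R u$, and similarly for $\hat u^\perp$. By Lemma \ref{wronskian}, the manifolds are transverse and both amplitudes are coordinates on their intersection. Reversing time and reflecting the plane shows that $M^2$ is the identity.

Now let $J$ and the orientation vary as well. We evaluate the symplectic form of this family of orbits on the sections $r=\text{const}$, and let $r\to\infty$ in the past and in the future. By \eqref{local}, $x$ and $dx/d\tau$ are $O(r^{-1/2})$, while $Y=r^{-1/4+i\omega}(z+o(1))$. The same estimates hold for derivatives with respect to the parameters, by analyticity. The momenta of the shape are of order $\sqrt r$ times its $\tau$-derivatives. With $\mathfrak l(z)=\frac12\operatorname{Im}(\bar z\,dz)$ we obtain, for a constant $c_*\neq0$,
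\[
dJ\wedge d\theta^++c_*\,d\mathfrak l(z^+)=dJ\wedge d\theta^--c_*\,d\mathfrak l(z^-).
\]
For $z=J^{1/2-2i\omega}\zeta$ we have $\mathfrak l(z)=J\,\mathfrak l(\zeta)-\omega|\zeta|^2dJ$. The terms without $dJ$ show that $\mathcal M$ reverses area. The terms with $dJ$ give
\[
d(\theta^+-\theta^-)=-c_*\big(\mathfrak l(\zeta^+)+\mathfrak l(\zeta^-)+\omega\,d(|\zeta^+|^2+|\zeta^-|^2)\big).
\]
Since $\mathfrak l(M\zeta)=-\mathfrak l(\zeta)$, this yields \eqref{excess}.
\end{proof}

Next consider the homothetic solution of energy $-1$, written as $r=r_{\max}\sech^2u$. For a normal Jacobi field with $J=0$, the function $W=r^{1/4}y$ satisfies
\[
\frac{d^2W}{du^2}+\Big(4\omega^2+\frac34\sech^2u\Big)W=0 .
\]
Let $S$ send the amplitude at ejection to the amplitude at collision. By reversibility and conservation of the Wronskian, $S$ is a real linear involution of determinant $-1$. It is not a Euclidean reflection, because the potential $\frac34\sech^2u$ has a non-zero reflection coefficient at every energy \cite[\S25]{LL}.

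We write $J=J_*e^s$ and let $J_*\to0$ along a sequence on which $J_*^{2i\omega}\to1$ for all the blocks of three bodies at once. Such a sequence exists by Dirichlet's approximation theorem. In terms of $Z=z/\sqrt{J_*}$, the scattering map converges to
\[
\mathcal M_s(Z)=e^{s(1/2-2i\omega)}\,\mathcal M\big(e^{-s(1/2-2i\omega)}Z\big).
\]
Its linear part $M_s$ is $M$ conjugated by a rotation through the angle $-2\omega s$.

\begin{lemma}\label{elliptic}
There is an interval of values of $s$ on which $M_sS$ is conjugate to a rotation through an angle $\alpha(s)$, with $\alpha'(s)\neq0$ and $e^{ik\alpha(s)}\neq1$ for $1\leq k\leq4$. Let $H_s$ be its invariant quadratic form, normalised so that $\{H_s\leq1\}$ has unit symplectic area. Then $H_s$ is invariant under $S$, and it is analytic and not constant in $s$.
\end{lemma}

\begin{proof}
The product of two involutions of determinant $-1$ is elliptic when their pairs of eigenlines separate each other, and it has trace $\pm2$ when they share an eigenline. The eigenlines of $M_s$ rotate rigidly with $s$, so both cases occur. Hence the trace is analytic and not constant, and the interval exists. Both involutions conjugate $M_sS$ to its inverse, so both preserve $H_s$. If $H_s$ were constant, the rotating eigenlines of $M_s$ would all be orthogonal pairs for it. Then it would be a multiple of $|Z|^2$, and $S$ would be a Euclidean reflection.
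\end{proof}

\subsection{From triple collision to infinity}

Let $B$ be one of the pairs $\{1,2\}$ and $\{2,3\}$, and let $v$ be the Jacobi vector between $B$ and the third body. For the pair we write $G$ for the angular momentum, $\varpi$ for the direction of the apocentre and $\ell$ for the eccentric anomaly. For $v$ we write $G'$ for the angular momentum, $\varphi$ for the polar angle and $e$ for the Kepler energy. Put
\[
\gamma=\varpi-\varphi,\qquad\chi=|G|+|G'|+|\gamma| .
\]

\begin{lemma}\label{far}
Suppose that the energy is near $-1$, and that at some time $|v|=\rho'$, $|e|\leq\rho'^{-3/2}$ and $\chi$ is small. Follow the solution in the direction of time in which $|v|$ decreases, until $|v|=\rho$, where $\rho\leq\rho'$ is large. Then $e$ changes by $O(\rho^{-3})$, and $G,G',\gamma,\varphi$ change by $O(\rho^{-1/2}\chi)$. If $\rho'=\sqrt R$ and there are other bodies at distances of order $R$, the same holds with additional errors $o(1)$ as $R\to\infty$.
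\end{lemma}

\begin{proof}
The acceleration of $v$ differs from the Keplerian one by $O(|v|^{-4})$. This gives the estimate for $e$, and a radial speed comparable to $|v|^{-1/2}$. The pair has a bounded period and feels a tidal field $O(|v|^{-3})$. In regularised variables the rates of change of $G$ and $\varpi$ are smooth, and they vanish when $G=\gamma=0$. So $G$, $G'$ and $\varpi$ change by $O(\chi|v|^{-3})$ per revolution. Also $\dot\varphi=O(\chi|v|^{-2})$. Gronwall's inequality gives the claim. The other bodies add a tidal field $O(R^{-3})$, acting for a time $O(R^{3/4})$ on vectors of length at most $\sqrt R$.
\end{proof}

\begin{lemma}\label{eject}
For each pair $B$ there is an ejection orbit $p_*$ which escapes parabolically and has no later collisions other than those of $B$. For every large $\rho$ there is an interval around $p_*$, shrinking to $p_*$ as $\rho\to\infty$, whose orbits reach $|v|=\rho$ with only such collisions. There $|e|\leq\rho^{-2}$, and $e$ takes the values $\rho^{-2}$ and $-\rho^{-2}$ at the two ends of the interval.
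\end{lemma}

\begin{proof}
We use McGehee's theorem for the collinear three-body problem \cite{Mc73}. Near infinity, the parabolic orbits with the binary $B$ form a real analytic cylinder in the regularised energy surface, and it separates the hyperbolic orbits from those that turn back. Take the incoming cylinder and cut it by the section of collisions of $B$. This gives a connected analytic curve $\Gamma$.

As long as only $B$ collides, $|v|$ is decreasing and concave. So each orbit from $\Gamma$ reaches, in finite time, either a collision of the other adjacent pair or a triple collision. In the second case its shape tends to $\mathbf a$ \cite{Mc74}. In both cases the number $\mathcal N$ of preceding collisions of $B$ is finite. It is locally constant in the first case. It drops by one under the return map of the section, so it is not constant on $\Gamma$.

Consider a point of the second kind. The nearby orbits on one side of the stable manifold of triple collision follow one branch of the unstable manifold in the collision manifold. This branch is a solution of zero energy. By the same concavity it reaches a collision which is not that of $B$. That collision is not triple, because $\sqrt r\,\dot r$ is non-decreasing and not constant along the branch. So these nearby orbits are of the first kind, and $\mathcal N$ is constant on each side.

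Thus the points of the second kind are locally the zeros of an analytic function on $\Gamma$. They cannot fill $\Gamma$, since $\mathcal N$ would then be constant. So they are isolated. If $\Gamma$ never crossed the stable manifold, $\mathcal N$ would be constant off a discrete set, which is impossible.

Reverse time at a crossing. We obtain $p_*$, with hyperbolic orbits on one side and returning orbits on the other. On $p_*$ we have $e=O(\rho^{-3})$ at $|v|=\rho$. Take the component of $p_*$ in the set of orbits that reach $|v|=\rho$ with $|e|<\rho^{-2}$. It shrinks to $p_*$, and $|e|=\rho^{-2}$ at its ends. The later change of $e$ is $O(\rho^{-3})$, so the sign of $e$ at an end tells whether the orbit escapes. Hence the two signs are opposite.
\end{proof}

For $p$ in this interval, let $\mathcal E_{p,\rho}$ send the amplitude of a normal Jacobi field to its value $(G,\gamma)$ at $|v|=\rho$. By Lemma \ref{far}, these linear maps converge to a map $\mathcal E$ as $\rho\to\infty$, uniformly in $p$. For $J=0$ and modulo rotations, the symplectic form on normal variations is $dG\wedge d\gamma$ up to sign. So $\mathcal E$ is invertible and preserves symplectic area. For incoming orbits the corresponding map $\overline{\mathcal E}$ is $\mathcal E$ followed by $G\mapsto-G$.

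The value of $G$ at any one collision of the orbit $p_*$ is a non-zero linear function of the amplitude, since $(G,\gamma)$ are coordinates on the normal variations there. By Lemma \ref{far}, these functions converge to the first component of $\mathcal E$.

\subsection{Chains of passages}

A \defn{passage} is a solution of energy $-1$, taken modulo rotations, for a block of three bodies. It starts with $|v|=\rho$ and $v$ incoming, and ends with $|v|=\rho$ and $v$ outgoing. Its incoming and outgoing pairs may be equal or different. We mark the values at the two ends by $-$ and $+$. We write $\Theta$ for the total variation of the argument of the vector joining the first and last bodies of the block.

A \defn{type} is a block of three bodies together with one of two colours. A \defn{chain} is a cyclic sequence of types with alternating colours. It includes a choice of incoming and outgoing pairs, such that the outgoing pair at the place $k$ is the incoming pair at the place $k+1$. It also includes signs $\epsilon_k$ and integers $\nu_k$.

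\begin{proposition}\label{chain}
There are constants $\eta_0,c_0>0$, and for each type an integer $\nu_0\geq1$, with the following property. For every large $\rho$ there are arbitrarily small $\Lambda>0$ such that, for every chain with $|\nu_k|\in\{\nu_0,\nu_0+1\}$, the problem
\begin{equation}\label{chaineq}
e_k^\pm=0,\qquad\Theta_k=2\pi\nu_k,\qquad(G,\gamma)_k^+=(G,\gamma)_{k+1}^-
\end{equation}
is essential on an open set $\mathcal O$ of sequences of passages. Moreover:
\begin{enumerate}
\item no point of $\partial\mathcal O$ satisfies the three equations with errors at most $\rho^{-2}/2$, $\eta_0$ and $\eta_0\Lambda$, respectively;
\item on $\overline{\mathcal O}$ we have $\chi^\pm_k\leq\Lambda/c_0$, and $\epsilon_kG_k^+$ and $\epsilon_kG_{k+1}^-$ are at least $c_0\Lambda$;
\item each passage in $\overline{\mathcal O}$ is collision-free. It has a middle part with shape near $\mathbf a$, between two almost collinear parts in which only the incoming, respectively outgoing, pair has close encounters. The number of these encounters at which the sign of $G$ is opposite to that of $G^\pm$ is constant on $\overline{\mathcal O}$.
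\end{enumerate}
\end{proposition}

The constants do not depend on the length of the chain. This matters, because the schedule will be chosen after them.

\begin{proof}
We describe passages with $J>0$, which will have $\nu_k>0$. Those with $\nu_k<0$ are their mirror images. Reflection replaces $Z$ by $-Z$, so it changes none of the linear maps.

\emph{Step 1: ellipses.} The maps $\mathcal E$ and $\overline{\mathcal E}$ carry the curve $\{H_s=I\}$ to ellipses of area $I$ in the plane $(G,\gamma)$. By Lemma \ref{elliptic} we can choose a value $s_0$ for each type so that, for $I=1$, ellipses of different types are distinct. Distinct concentric ellipses of equal area meet transversally.

Changing the ratio of the two areas moves the directions of the intersection points. So we can choose a value $I$ near $1$ for each type such that all these points avoid countably many given lines. We avoid the line $G=0$, and the lines on which $G$ vanishes at some collision of an orbit $p_*$ or of its time reverse.

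The intersection points come in antipodal pairs. For each $k$ choose one with $\sgn G=\epsilon_k$. Take small discs around its two preimages, in which the unknowns $Z_k^+$ and $Z_{k+1}^-$ will lie. On these discs, the value of $G$ at each collision has a constant sign, and all but finitely many of these signs equal $\epsilon_k$.

\emph{Step 2: many scatterings.} Multiply the discs by a small number $\delta$. A passage will scatter $n$ times along the Euler parabola, with homothetic motions in between. Put $F_s=\mathcal M_s\circ S$. The limit equations for a chain are
\begin{equation}\label{reduced}
Z^+=F_s^n(SZ^-),\qquad\sum(\text{variations of }\theta)=2\pi\nu,\qquad\mathcal EZ_k^+=\overline{\mathcal E}Z_{k+1}^- ,
\end{equation}
where each passage has its own unknown $s$ near $s_0$.

The map $F_s$ is analytic and preserves area. By Lemma \ref{elliptic} it has a Birkhoff normal form \cite{SM}: in coordinates tangent to the identity, it is a rotation of the ellipses of $H_s$ through the angle $\alpha(s)+O(|Z|^2)$, up to an error $O(|Z|^4)$. During $n=O(\delta^{-2})$ iterations, $H_s$ therefore changes by a factor $1+O(\delta)$, and the angle advances by $n\alpha(s)+O(1)$.

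By \eqref{excess}, one variation of $\theta$ exceeds $2\pi$ by a definite quadratic form plus $O(\delta^3)$. The mean of this form on $\{H_s=I\}$ is $\lambda_sI$, with $\lambda_s\neq0$. Its oscillating part is a coboundary for $M_sS$, because $e^{2i\alpha}\neq1$. The sum in \eqref{reduced} is thus
\[
2\pi n+n\lambda_sH_s(Z^-)+O(\delta).
\]
Let $n$ be the integer part of $2\pi/(|\lambda_{s_0}|I\delta^2)$, or the next integer, and put $\nu=n+\sgn\lambda_{s_0}$. This defines $\nu_0$.

Write the first equation of \eqref{reduced} in polar coordinates. Lift its angular part with the multiple of $2\pi$ nearest to $n\alpha(s_0)$, and divide that part by $n$. In units of $\delta$, and up to constant factors, the equations converge uniformly as $\delta\to0$ to
\[
H_s(Z^+)=H_s(Z^-),\qquad\alpha(s)=\alpha(s_0),\qquad\lambda_sH_s(Z^-)=\lambda_{s_0}I,\qquad\mathcal EZ_k^+=\overline{\mathcal E}Z_{k+1}^- .
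\]
These say that $s=s_0$ and that $Z_k^+$ and $Z_{k+1}^-$ correspond to the chosen intersection point. The solution is unique and non-degenerate. Each unknown is controlled by the equations of at most two consecutive passages. Hence, if all errors are below a constant independent of the chain, all unknowns are interior. This gives $\eta_0$ and $c_0$. We now fix $\delta$ small.

\emph{Step 3: true passages.} Fix $\rho$ large, so that all the maps $\mathcal E_{p,\rho}$ are close to $\mathcal E$. We assemble a passage with $J=J_*e^s$ from $2n$ transitions, alternately incoming and outgoing. The unknowns are $s$ and the data in Lemma \ref{transition}.

An incoming transition is joined to the next one by a piece near the Euler parabola, where lengths are measured in units of $J^2$. An outgoing transition is joined to the next one by a piece near the homothetic solution; there we divide the two normal matching equations by $\sqrt{J_*}$. The first and last transitions have their parameters $p^\pm$ in the intervals of Lemma \ref{eject}, and they are continued to $|v|=\rho$. We divide the last equation of \eqref{chaineq} by $\Lambda=\delta\sqrt{J_*}$.

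Let $J_*\to0$. By Lemma \ref{transition}, and because $J=o(\sqrt{J_*})$, all the equations converge uniformly. In the limit they have the following structure.
\begin{itemize}
\item Near the parabola, they say that a solution of zero energy has the limiting shape $\mathbf a$ in both directions. By Lemma \ref{scatter} they are non-degenerate and give the map $\mathcal M_s$.
\item Near the homothetic solution, the two collinear equations involve only the two adjacent values of $p$. The homothetic solution solves them. It is non-degenerate, because an element of the kernel would be a Jacobi field of the convex collinear action that vanishes at both ends. The normal equations then give the map $S$.
\item The variation of $\theta$ on the pieces of finite size tends to zero.
\end{itemize}
After eliminating these unknowns by \textbf{(D3)}, we are left with $e(p^\pm)=0$ and with \eqref{reduced}, in which $\mathcal E_{p,\rho}$ replaces $\mathcal E$. This problem is essential by Lemma \ref{eject}, Step 2 and \textbf{(D2)}.

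Every estimate used involves at most two consecutive passages, and there are finitely many possibilities for these. So essentiality and the first claim hold for one small $J_*$ and all chains. On the two almost collinear parts, the normal displacement is $\sqrt{J_*}$ times a Jacobi field, up to $o(\sqrt{J_*})$. The other two claims follow from this, from Step 1, and from Lemma \ref{far} for the distant encounters.
\end{proof}

\section{Solutions of the $N$-body problem}

\subsection{Cabling the core}

Consider a schedule of type $\mathbf B_2$ with an even number of hits per period. Let $C_k$ be the block of the $k$th hit. Let $B_k$ and $t_k$ be the core and the duration of the following phase. Let $\Pi_k$ be the Kepler period of the pair $B_k$ at the energy $-1$. We colour the hits alternately, and choose $\epsilon_k$ and $\nu_k$ as in Proposition \ref{chain}.

\begin{proposition}\label{cable}
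There is $\eta>0$, depending only on the masses, with the following property. Suppose that the pinned problem for such a schedule is essential on a set $\mathcal U$ in which all solutions are $\eta$-straight. For large $R$, let $l_k$ be integers with
\[
l_k=\epsilon_kR^{3/2}t_k/\Pi_k+O(1).
\]
Then, for all large $R$, equation \eqref{newton} has a collision-free solution of energy $-1$ and size of order $R$, which is periodic up to a rotation. It satisfies \textbf{\upshape(R1)}, or \textbf{\upshape(R2)} with any value of $J$ given in advance, according to the equation used for the pinned problem. Its braid is that of a pinned motion in $\mathcal U$, dressed with $T_{C_k}^{\nu_k}$ at the hits and with $T_{B_k}^{l_k}$ in the phases.
\end{proposition}

\begin{proof}
We choose $\rho$ large, then $\Lambda$ small, and then $\eta$ much smaller than $\Lambda$. The precise requirements appear below. We shrink $\mathcal U$ around its solutions. We cut the desired orbit into passages and half phases, all of total energy $-1$. In the half phases the binary is regularised.

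\emph{The unknowns.} A half phase is described by its state at $|v|=\sqrt R$ next to the adjacent hit. This state has slow and fast components.

The \emph{slow} components are the state of the system with the block merged, and the direction $\varphi$ and energy $e$ of $v$. They are measured with $R$ as the unit of length and $R^{3/2}$ as the unit of time. They correspond to the coordinates $(\xi,\varphi,E)$ of a collision orbit in \eqref{peri}, and they range over $\mathcal U$. The duration $t_k'$ of each phase is a further unknown, near $t_k$.

The \emph{fast} components are $G$, $G'$ and $\gamma$, each of absolute value less than $2\Lambda/c_0$, and the lifted anomaly $\ell$, with $|\ell|<R$. The energy of the binary is determined by the total energy.

The remaining unknown is a point of $\mathcal O$. Each passage takes its orientation and the state of the other bodies from the preceding half phase at $|v|=\rho$. It is then evolved by \eqref{newton}, which changes it by $o(1)$ as $R\to\infty$. At its ends we lift $\ell$ so as to count the close encounters from its middle part.

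\emph{The half phases.} Follow a half phase from $|v|=\sqrt R$ to the middle of the phase. In the slow units, it starts at the distance $R^{-1/2}$ from collision, with an angular momentum $O(R^{-1/2})$. The finite size of the binary adds a force $O(R^{-2}|v|^{-4})$, whose total work is $O(R^{-1/2})$. So, in regularised variables, the slow motion converges uniformly to the corresponding collision orbit.

In the original units, the integral of the tidal field on the binary over this part is $O(R^{-3/4})$. Hence $G$ and $\varpi$ change by $o(1)$, and $\ell$ advances at the mean rate $2\pi/\Pi_k+o(1)$.

In the other direction, from $|v|=\sqrt R$ to $|v|=\rho$, Lemma \ref{far} applies. This part lasts a time $O(R^{3/4})$. So $\ell$ changes by $O(R^{3/4})$, and the slow state of the other bodies by $o(1)$.

\emph{The equations.} We match the states at $|v|=\rho$ and in the middle of each phase. The energy of the binary then matches automatically. We lift the equation for $\ell$ by requiring $|l_k|+2d_k$ close encounters between the middle parts of the passages $k$ and $k+1$. Here $d_k$ is the constant number of those with the sign $-\epsilon_k$, given by Proposition \ref{chain}. We lift the equation for the outgoing direction by means of $\nu_k$.

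Straightness bounds the difference of the collision directions by $2\eta$ along a phase and by $3\eta$ across a hit. Up to errors $o(1)$, the equations are therefore as follows.
\begin{enumerate}
\item The slow unknowns solve the pinned problem with the durations $t_k'$. A prescribed $J$ becomes $J/\sqrt R\to0$ in the slow units.
\item $t_k'=t_k$. This is the equation for $\ell$ in the middle of the phase, divided by $R^{3/2}$.
\item $\ell/R=0$ for each half phase. This is the equation for $\ell$ at $|v|=\rho$.
\item The values $(G,G',\gamma)$ of a half phase equal those at the adjacent end of a passage, up to $O(\rho^{-1/2}\Lambda)$.
\item $e_k^\pm=O(\rho^{-3})$ and $\Theta_k=2\pi\nu_k+O(\eta+\Lambda)$.
\item The values $(G,\gamma)$ of the two halves of a phase agree up to $O(\eta)$.
\end{enumerate}
By the fourth group, the sixth can be replaced by
\[
(G,\gamma)_k^+=(G,\gamma)_{k+1}^-+O(\rho^{-1/2}\Lambda+\eta).
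\]
The constants in these errors depend only on the masses. We choose $\rho$, $\Lambda$ and $\eta$ so that the errors are below the margins in Proposition \ref{chain}, and so that the error in the fourth group is less than $c_0\Lambda/2$.

Now let all the errors decrease linearly to zero. For large $R$, no solution appears on the boundary. At the end of this homotopy we have the pinned problem, the problem \eqref{chaineq}, and equations that fix the other unknowns. This system is essential by \textbf{(D2)}. So the true system has a solution.

\emph{The braid.} In the phase $k$, outside the passages, $G$ keeps the sign $\epsilon_k$. So there is no collision. At each close encounter the relative vector of the pair turns once, in the sense given by $G$, and between encounters it stays close to the line. The pair thus contributes $T_{B_k}$ to the power $\epsilon_k(|l_k|+2d_k-2d_k)=l_k$. The middle part of the $k$th passage keeps a shape near $\mathbf a$ and makes $\nu_k$ turns, so it contributes $T_{C_k}^{\nu_k}$. On the large scale, the solution is close to a pinned motion in $\mathcal U$.
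\end{proof}

\subsection{Realisation of all pure braids}

\begin{theorem}\label{main}
Let $N\geq4$, let $m_1,\dots,m_N$ be any positive masses, and let $h<0$ and $g\in P_N$.
\begin{enumerate}
\item Equation \eqref{newton} has infinitely many collision-free periodic solutions of energy $h$ whose braid is conjugate to $g$.
\item For every $J\in\R$, it has infinitely many collision-free solutions of energy $h$ and angular momentum $J$ which are periodic up to a rotation, and whose braid is conjugate to $g$ modulo the centre of $P_N$.
\end{enumerate}
\end{theorem}

\begin{proof}
By scaling we may take $h=-1$. We use \textbf{(R1)} for the first statement and \textbf{(R2)} for the second. Take $\eta$ from Proposition \ref{cable}, and a good schedule of type $\mathbf A_3$ from Proposition \ref{pinned}.

Consider one rest, with core $C$. By Lemma \ref{generate}, its dressing can be written as
\[
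w=T_C^{\,m}\,T_{B^1}^{\,b_1}\cdots T_{B^r}^{\,b_r},
\]
where the $B^i$ are adjacent pairs in $C$ and $B^1$ is the core of the preceding arc. Divide the rest into $r$ time intervals, the first of them longer than that arc. Give the $i$th interval the core $B^i$, and count the arc as part of the first interval.

Subdivide the rest finely, and choose the signs $\epsilon_k$, so that
\begin{equation}\label{balance}
\sum\epsilon_kt_k=0\quad\text{over each of the $r$ intervals.}
\end{equation}
This is possible because the arc is less than half of the first interval. Make the number of hits in the rest, including its two ends, a multiple of four larger than $4|m|$. Do this for every rest. By Lemma \ref{fill} we obtain a schedule of type $\mathbf B_2$ to which Proposition \ref{cable} applies.

By \eqref{balance}, for every large $R$ we can choose the integers $l_k$ so that their sum over the $i$th interval is $b_i$. In each rest, each colour occurs an even number of times. Group the hits of each colour in twos, and give them $\nu_k=\nu_0$ and $\nu_k=-\nu_0$. In $|m|$ of these groups, raise one of the two absolute values by one, so that $\sum\nu_k=m$.

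Since $T_C$ is central in $P_C$, the twists of Proposition \ref{cable} multiply to $w$ over the rest and its preceding arc. The solution therefore has the braid $g$. Its size is of order $R$, so letting $R\to\infty$ gives infinitely many solutions.
\end{proof}

\begin{corollary}\label{zero}
For $N\geq4$ and all positive masses, every free homotopy class of loops in the space of collision-free planar configurations modulo rotations contains a solution with zero angular momentum.
\end{corollary}

\begin{proof}
The fundamental group of this space is $P_N$ modulo its centre. Take $J=0$ in Theorem \ref{main}.
\end{proof}

\begin{remark}
One phase of the final schedule can be made shorter than all the others. For large $R$ the constructed period is then the least period, so the solutions are not multiple covers.
\end{remark}

\begin{remark}\label{three}
The second part of Theorem \ref{main} fails for $N=3$. When $J^2|h|$ is large, the accessible shapes form three disjoint discs, one around each binary collision \cite{MS}. Only the powers of a single twist can then occur. With four or more bodies this obstruction disappears: a tight binary holds the energy, and the rest of the system can be so large that any given $J$ is negligible.
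\end{remark}

\end{document}
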